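\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newcommand{\op}{\operatorname}
\newcommand{\vol}{\op{vol}}
\newcommand{\Ric}{\op{Ric}}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}

\begin{document}

\title{Almost maximal volume entropy without a diameter bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which closed orientable $3$-manifolds carry metrics with $\Ric\geq-2$ and volume entropy arbitrarily close to the maximal value $2$. They are exactly those whose fundamental group has exponential growth. If the volumes must stay bounded, they are the hyperbolic manifolds and the manifolds with a cusped hyperbolic piece. In each dimension $n\geq4$, every finitely presented group of exponential growth is the fundamental group of manifolds of almost maximal volume entropy. In all dimensions, such manifolds contain a large non-collapsed region close to a hyperbolic manifold.
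\end{abstract}

\maketitle

\section{Introduction}

The volume entropy of a closed Riemannian $n$-manifold $M$ with universal cover $\tilde M$ is
$$h(M)=\lim_{R\to\infty}\frac1R\ln\vol B_R(\tilde x),\qquad \tilde x\in\tilde M.$$
It is the exponential growth rate of an orbit of $\pi_1(M)$, so it is positive exactly when $\pi_1(M)$ has exponential growth.

If $\Ric\geq-(n-1)$, then $h(M)\leq n-1$. Ledrappier-Wang \cite{LW} proved that equality holds only for hyperbolic metrics (see also \cite{Li}, and \cite{BMZ} for finite volume and bounded curvature). Chen-Rong-Xu \cite{CRX} proved stability under a diameter bound: if $\op{diam}(M)\leq D$ and $h(M)\geq n-1-\epsilon(n,D)$, then $M$ is diffeomorphic to a hyperbolic manifold. Chen \cite{Ch} and Chen-Xu \cite{CX} extended the stability to Alexandrov and $\op{RCD}$ spaces, using the work \cite{CDNPSW}.

The Gromov-Thurston manifolds \cite{GT} show that the diameter bound cannot be dropped. Schroeder-Shah \cite{SS} asked whether a volume bound can replace it, and showed that it cannot. Both families come from hyperbolic manifolds, by a change along a codimension two submanifold or in the cusps. This leaves the following problem.

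\smallskip
\emph{Which closed manifolds admit metrics with $\Ric\geq-(n-1)$ and volume entropy arbitrarily close to $n-1$, either with no further condition or with bounded volume?}
\smallskip

For instance, must the simplicial volume be positive, or the fundamental group non-amenable? Can the metrics collapse? The last question is due to Ledrappier and Wang, and was answered under a diameter bound in \cite[Remark 0.8]{CRX}. We solve the problem in dimension three, and answer these three questions in every dimension $n\geq3$.

By a \emph{hyperbolic piece} of a closed orientable $3$-manifold we mean a hyperbolic prime summand, or a hyperbolic piece of the torus decomposition of a prime summand. Those of the second kind are called \emph{cusped}.

\begin{Thm}\label{T1}
Let $M$ be a closed orientable $3$-manifold.

{\rm(1.1.1)} There are metrics $g_i$ on $M$ with $\Ric\geq-2$ and $h(M,g_i)\to2$ if and only if $\pi_1(M)$ has exponential growth.

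{\rm(1.1.2)} There are such metrics with $\sup_i\vol(M,g_i)<\infty$ if and only if $M$ is hyperbolic or has a cusped hyperbolic piece.

In both cases the $g_i$ can be chosen with $\sec\geq-1$.
\end{Thm}

Thus the supremum of $h$ under $\Ric\geq-2$ is always $0$ or $2$. It is $2$ on Sol manifolds, and on the product of a circle with a surface of genus at least two. Statement (1.1.1) is the case $n=3$ of the next result.

\begin{Thm}\label{T2}
Let $M$ be a closed orientable $n$-manifold, $n\geq3$, whose fundamental group has exponential growth, and let $\epsilon>0$. There is a closed simply connected $n$-manifold $W$, with $W=S^3$ if $n=3$, such that $M\#W$ carries a metric with
$$-1\leq\sec\leq\epsilon,\qquad h\geq n-1-\epsilon.$$
\end{Thm}

For $n\geq4$ every finitely presented group of exponential growth therefore occurs as the fundamental group. If the group is solvable, the simplicial volume vanishes \cite{Gr}, and so does the bottom of the spectrum of the universal cover \cite{Br}. We do not decide when $W$ can be omitted for $n\geq4$.

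Although the fundamental group is unrestricted, the local geometry is not.

\begin{Thm}\label{T3}
Let $M_i$ be closed $n$-manifolds, $n\geq2$, with $\Ric\geq-(n-1)$ and $h(M_i)\to n-1$. After passing to a subsequence, there are $x_i\in M_i$ such that
$$(\tilde M_i,\tilde x_i,\pi_1(M_i))\xrightarrow{GH}(\HH^n,o,G),$$
where $G$ is discrete and acts freely. In particular $(M_i,x_i)$ converges, without collapse, to the complete hyperbolic $n$-manifold $\HH^n/G$.
\end{Thm}

Let $v_n>0$ be the infimum of the volumes of complete hyperbolic $n$-manifolds. Volume convergence gives the following.

\begin{Cor}
If $M$ is closed, $\Ric\geq-(n-1)$ and $h(M)\geq n-1-\epsilon$, then $\vol(M)\geq v_n-\Psi(\epsilon|n)$, where $\Psi(\epsilon|n)\to0$ as $\epsilon\to0$.
\end{Cor}

We now outline the proofs. Theorem \ref{T3} rests on the idea of \cite{CRX,Ch}. Almost maximal entropy makes the Laplacian comparison almost sharp on some large balls. In the limit one gets a function with $|\nabla b|=1$ and $\Delta b=n-1$, hence a warped product, and the Margulis lemma is then used to exclude collapse. In those papers the diameter bound moves the good balls to the base point and makes the limit group cocompact. We instead choose the base point at random, weighted by the square of the Patterson-Sullivan mass. This gives a whole balanced family of functions $b$ (compare the use of two such functions in \cite{Wa}). A symmetry of the weight then replaces cocompactness, as in the density theorem for invariant random subgroups \cite{ABB}. This is done in Section 3.

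That proof sees only the part of $M$ where the weight is concentrated. In Section 4 we show that the rest can be changed at will. We cut a very sparse set out of a hyperbolic manifold, and re-embed the remainder so that paths crossing certain small discs spell prescribed words in $\pi_1(M)$. A large conformal factor hides the curvature of the added part. Related phenomena are the amenable groups of almost maximal growth in \cite{AGG}, and the increase of entropy by a local change of metric in \cite{KSX}. Theorem \ref{T1} is proved in Section 5.

\section{Preliminaries}

Manifolds are connected. We write $V(r)$ for the volume of an $r$-ball in $\HH^n$, and $N_r(S)$ for the $r$-neighborhood of a set $S$. For equivariant Gromov-Hausdorff convergence see \cite{FY}.

\subsection{Horofunctions}
A horofunction on $\tilde M$ is a locally uniform limit of functions $d(\cdot,z)-d(o,z)$ with $z\to\infty$. It is $1$-Lipschitz, and it decreases at unit speed along some ray from each point. If $\Ric\geq-(n-1)$, every horofunction $\xi$ satisfies $\Delta\xi\leq n-1$ as a distribution.

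\begin{Thm}[{\cite[Section 2]{LW}}]\label{PS}
Let $M$ be closed, with $h=h(M)>0$. There is a probability measure $\nu$ on the space of horofunctions such that $\rho(x)=\int e^{-h\xi(x)}d\nu(\xi)$ is $\pi_1(M)$-invariant.
\end{Thm}

\subsection{Ricci limit spaces}
Let $(X_i,x_i)$ be complete $n$-manifolds with $\Ric\geq-(n-1)$, and let $m_i=\vol/\vol B_1(x_i)$. A subsequence converges, inside a common proper metric space, to an $\op{RCD}^*(-(n-1),n)$-space $(X,m,o)$. We use the following facts.

\begin{Thm}[\cite{CC1,CC2}; for (2.2.3) see also \cite{KM}]\label{CC}
\

{\rm(2.2.1)} If $\vol B_1(x_i)\to0$, then $X$ has Hausdorff dimension at most $n-1$. Otherwise the volumes converge to the Hausdorff measure $\mathcal H^n$, which has density $1$ at a dense set of points.

{\rm(2.2.2)} If $\vol B_r(x_i)\to V(r)$ for all $r$, then $X=\HH^n$.

{\rm(2.2.3)} Let $X$ be a smooth Riemannian $n$-manifold and $R>1$. For large $i$ there are topological embeddings $B_R(o)\to X_i$ that converge uniformly to the identity and whose images contain $B_{R-1}(x_i)$. If $X$ is closed, $X_i$ is diffeomorphic to $X$.
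\end{Thm}

Mosco convergence of the energies \cite{GMS,AH} has the following consequence. Let uniformly Lipschitz functions $u_i$ converge locally uniformly to $u$, and let $\psi$ be Lipschitz with compact support in $X$. Then there are Lipschitz functions $\psi_i$, with uniformly bounded values and supports, such that
\begin{equation}\label{mosco}
\int\psi_i\,dm_i\to\int\psi\,dm,\qquad\int\langle\nabla u_i,\nabla\psi_i\rangle dm_i\to\int\langle\nabla u,\nabla\psi\rangle dm.
\end{equation}

\begin{Thm}[{\cite[Theorem 1.2]{CDNPSW}}]\label{warp}
If $b$ is a locally Lipschitz function on $X$ with $|\nabla b|=1$ a.e.\ and $\Delta b=n-1$, then $X$ is a warped product $\RR\times_{e^t}X'$ with first coordinate $b$.
\end{Thm}

In this situation every unit speed minimizing geodesic $c$ satisfies
\begin{equation}\label{ode}
e^{b(c(t))-b(c(0))}=\cosh t+a\sinh t\quad\text{for some }|a|\leq1.
\end{equation}
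Indeed, the distance from $(t,y)$ to $(t',y')$ equals the distance from $(t,0)$ to $(t',d(y,y'))$ in $\HH^2=\RR\times_{e^t}\RR$, which increases with $d(y,y')$. So three points of $c$ can be placed isometrically on a geodesic of $\HH^2$, with the same first coordinates. In $\HH^2$ the formula is elementary.

The generalized Margulis lemma of Kapovitch-Wilking has the following standard consequence (see \cite[Introduction]{CRX}).

\begin{Thm}[\cite{KW}]\label{KW}
Let the $X_i$ be the universal covers of manifolds $M_i$, and let $\pi_1(M_i)$ converge to a group $G$ of isometries of $X$. Then the identity component $G_0$ is nilpotent.
\end{Thm}

\subsection{Hyperbolic manifolds}

\begin{Thm}\label{fib}
For each $n\geq3$ there is a closed orientable hyperbolic $n$-manifold $N_*$ with an epimorphism $\pi_1(N_*)\to\ZZ$ whose kernel is finitely generated. For $n=3$ one can take $N_*$ to fiber over the circle.
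\end{Thm}

For $n=3$ this is \cite{Jo}. In general, cocompact arithmetic lattices of simplest type are virtually RFRS \cite{BHW,Ag}, and their first $L^2$-Betti number vanishes for $n\geq3$ \cite{Do}. Kielak's theorem \cite{Ki} then gives the epimorphism on a subgroup of finite index.

\begin{Thm}[{\cite[Theorem A]{Ya}}]\label{yang}
A non-elementary discrete group of isometries of $\HH^n$ contains subsemigroups with quasiconvex orbits whose exponential growth rates tend to that of the group.
\end{Thm}

\section{Hyperbolic limits}

In this section we prove Theorem \ref{T3}. Put $\Gamma_i=\pi_1(M_i)$.

\subsection{Base points of small defect}
Let $M$ be one of the $M_i$. Put $\epsilon=n-1-h$, and let $\nu,\rho$ be as in Theorem \ref{PS}. The function $\ln\rho$ is $(n-1)$-Lipschitz. For a horofunction $\xi$, the measure $D_\xi=(n-1)\vol-\Delta\xi$ is nonnegative. Since $|\nabla\xi|=1$ a.e., the chain rule gives
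$$\Delta\rho=hD-h\epsilon\rho\vol,\qquad D=\int e^{-h\xi}D_\xi\,d\nu(\xi).$$
So $D$ descends to $M$. Multiply by $\rho$ and integrate over $M$. In terms of the nonnegative measure $\mu=|\nabla\ln\rho|^2\vol+h\rho^{-1}D$, the result is
\begin{equation}\label{energy}
\int_M\rho^2d\mu=h\epsilon\int_M\rho^2d\vol.
\end{equation}
Let $P$ be the probability measure on $M$ proportional to $\rho^2\vol$. We lift $\mu$ to $\tilde M$.

\begin{Lem}\label{defect}
For $R\geq1$, $\displaystyle\int_M\frac{\mu(B_R(\tilde x))}{\vol B_1(\tilde x)}\,dP(x)\leq C(n,R)\,\epsilon$.
\end{Lem}

\begin{proof}
If $d(\tilde x,\tilde y)<R$, then $\rho(x)\leq e^{(n-1)R}\rho(y)$, and $\vol B_R(\tilde y)\leq C(n,R)\vol B_1(\tilde x)$ by Bishop-Gromov. Fubini's theorem on $(\tilde M\times\tilde M)/\pi_1(M)$ gives
$$\int_M\rho(x)^2\frac{\mu(B_R(\tilde x))}{\vol B_1(\tilde x)}dx=\int_M\int_{B_R(\tilde y)}\frac{\rho(x)^2}{\vol B_1(\tilde x)}\,d\tilde x\,d\mu(y)\leq C(n,R)\int_M\rho^2d\mu.$$
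Now apply \eqref{energy}.
\end{proof}

By Markov's inequality and a diagonal argument, there are sets $A_i\subset M_i$ with $P_i(A_i)\to1$ such that
\begin{equation}\label{good}
\sup_{x\in A_i}\frac{\mu_i(B_R(\tilde x))}{\vol B_1(\tilde x)}\to0\quad\text{for every }R.
\end{equation}

\subsection{The limit of the universal covers}

\begin{Prop}\label{cover}
If $x_i\in A_i$, then $(\tilde M_i,\tilde x_i)\to(\HH^n,o)$ and $\rho_i/\rho_i(x_i)\to1$ locally uniformly.
\end{Prop}

\begin{proof}
We may pass to subsequences. Let $(X,m,o)$ be a limit of $(\tilde M_i,m_i,\tilde x_i)$. The functions $\ln\rho_i$ are uniformly Lipschitz, and by \eqref{good} their gradients tend to $0$ in $L^2_{\rm loc}(m_i)$. The Poincar\'e inequality gives the second assertion.

Choose $\xi$ at random with law $\rho_i(x_i)^{-1}e^{-h_i\xi(\tilde x_i)}\nu_i$, and put $\xi_i=\xi-\xi(\tilde x_i)$. Then
\begin{equation}\label{mean}
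\mathbb E\,e^{-h_i\xi_i(y)}=\rho_i(y)/\rho_i(x_i).
\end{equation}
Extend $\xi_i$ to the common ambient space by $z\mapsto\inf_y(\xi_i(y)+d(y,z))$. These random functions take values in a compact metrizable space of $1$-Lipschitz functions. By Skorokhod's theorem we may assume that $\xi_i\to b$ almost surely. From \eqref{mean} we get
\begin{equation}\label{balance}
\mathbb E\,e^{-(n-1)b(z)}=1\quad\text{for all }z\in X.
\end{equation}

Claim 1: Almost surely, $|\nabla b|=1$ a.e.\ and $\Delta b=n-1$.

The descending rays of $\xi_i$ subconverge to descending rays of $b$. So the pointwise Lipschitz constant of $b$ is $1$ everywhere, and $|\nabla b|=1$ a.e.\ by \cite{Che}. On $B_R(\tilde x_i)$ the weights $e^{-h_i\xi(y)}/\rho_i(y)$ and $e^{-h_i\xi(\tilde x_i)}/\rho_i(x_i)$ differ by a bounded factor. Hence \eqref{good} implies
$$\mathbb E\,D_{\xi_i}(B_R(\tilde x_i))/\vol B_1(\tilde x_i)\to0\quad\text{for every }R.$$
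Along a subsequence these ratios tend to $0$ almost surely. Applying \eqref{mosco} to $\xi_i$ gives $\Delta b=n-1$.

Claim 2: For all $z,y\in X$, we have $\cosh d(z,y)=\mathbb E\,e^{b(y)-nb(z)}$.

Let $c$ be a unit speed minimizing geodesic from $z$ to $y$. By Claim 1 and \eqref{ode},
$$e^{b(c(t))-b(z)}=\cosh t+a_b\sinh t,\qquad|a_b|\leq1.$$
Differentiating \eqref{balance} along $c$ at $t=0$ gives $\mathbb E(a_be^{-(n-1)b(z)})=0$. Multiply the last display by $e^{-(n-1)b(z)}$ and take expectations. This proves the claim.

Claim 3: There is a continuous function $\kappa>0$ on $X$ with $m(B_r(z))=\kappa(z)V(r)$ for all $z$ and $r$.

Claim 1 gives $\Delta e^b=ne^b$. By Claim 2, $\Delta\cosh r_z=n\cosh r_z$, where $r_z=d(z,\cdot)$. Test this against $\phi(r_z)$, with $\phi$ smooth and compactly supported in $[0,\infty)$:
$$-\int\phi'(r_z)\sinh r_z\,dm=n\int\phi(r_z)\cosh r_z\,dm.$$
So the push-forward of $m$ by $r_z$ is a multiple of $\sinh^{n-1}r\,dr$. Letting $r\to\infty$ in $B_r(z)\subset B_{r+d(z,y)}(y)$ gives $\kappa(z)\leq e^{(n-1)d(z,y)}\kappa(y)$. Thus $\kappa$ is continuous.

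By Claim 3, $X$ has Hausdorff dimension $n$. By (2.2.1), the sequence does not collapse and $m$ is a multiple of $\mathcal H^n$. The density of $\mathcal H^n$ is continuous by Claim 3, and equals $1$ on a dense set. So $\mathcal H^n(B_r(o))=V(r)$ for all $r$, and (2.2.2) applies.
\end{proof}

\subsection{Discreteness and freeness of the limit action}
For $y\in\tilde M_i$ put
$$S(y)=\{\gamma\in\Gamma_i:d(y,\gamma y)\leq2\},\qquad q(y)=\#S(y).$$
The function $q$ is $\Gamma_i$-invariant. A maximal separated subset of an orbit and Bishop-Gromov give
\begin{equation}\label{pack}
\#\{\gamma:d(y,\gamma y)\leq R\}\leq C(n,R)\,q(y).
\end{equation}

\begin{Lem}\label{drop}
Let $x_i\in A_i$ and $(\tilde M_i,\tilde x_i,\Gamma_i)\to(\HH^n,o,G)$, with $G$ not discrete. Let $\Omega$ be the set of $y\in\HH^n$ such that $q(y_i)<q(\tilde x_i)$ for all large $i$ whenever $y_i\to y$. Then $\Omega$ is open, and $\vol(\Omega\cap B_R(o))/V(R)\to1$ as $R\to\infty$.
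\end{Lem}

\begin{proof}
A point lies in $\Omega$ exactly when, for all large $i$, the inequality holds at all points of $\tilde M_i$ in some fixed neighborhood of it. So $\Omega$ is open.

The group $G_0$ is nontrivial, and is nilpotent by Theorem \ref{KW}. So it fixes a point of $\HH^n\cup\partial\HH^n$. Its fixed set is $G$-invariant. If it fixes no interior point, it fixes at most two boundary points. Hence one of the following holds:

(a) $G$ preserves a proper totally geodesic subspace $E$, and $G_0$ fixes no boundary point outside $\partial E$;

(b) $G$ fixes a boundary point $\zeta$, and $G_0$ fixes no other boundary point.

Let $\theta$ be a boundary point outside $\partial E$, respectively different from $\zeta$. Let $y_t$ be the ray from $o$ to $\theta$. There is $R_0$, independent of $t$, such that
\begin{equation}\label{R0}
g\in G,\quad d(y_t,gy_t)\leq2\quad\Longrightarrow\quad d(o,go)\leq R_0.
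\end{equation}
In case (a), this holds because the projection to $E$ is equivariant and $1$-Lipschitz, and the projections of the $y_t$ are bounded. In case (b), the displacement of $g$ does not increase along the ray from $y_t$ to $\zeta$, and these rays pass within a bounded distance of $o$.

Fix an integer $J>C(n,R_0+2)$, with $C$ as in \eqref{pack}. Since $G_0$ is connected and moves $\theta$, there are $a_1,\dots,a_J\in G_0$ with $d(o,a_jo)<1$ and with the points $a_j\theta$ distinct. For large $t$, the points $a_jy_t$ have mutual distances greater than $5$.

Fix such a $t$, let $y_i\to y_t$, and let $a_{j,i}\in\Gamma_i$ converge to $a_j$. For large $i$ the sets $a_{j,i}S(y_i)$ are pairwise disjoint. By \eqref{R0}, their elements move $\tilde x_i$ by at most $R_0+2$. Therefore
$$Jq(y_i)\leq C(n,R_0+2)\,q(\tilde x_i),$$
and $y_t\in\Omega$. So $\Omega$ contains a tail of almost every ray from $o$. The lemma follows by dominated convergence.
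\end{proof}

\begin{Prop}\label{discrete}
Along a subsequence, there are $x_i\in A_i$ for which the limit group is discrete.
\end{Prop}

\begin{proof}
Suppose not. For an integer $R\geq1$ and $x\in M_i$, put
$$t_i^R(x)=\frac1{V(R)}\int_{B_R(\tilde x)}\frac{\rho_i(y)}{\rho_i(x)}dy,\qquad f_i^R(x)=\frac1{V(R)}\int_{B_R(\tilde x)\cap\{q<q(\tilde x)\}}\frac{\rho_i(y)}{\rho_i(x)}dy.$$
Both lie in $[0,e^{(n-1)R}]$. The measure $\rho_i(x)\rho_i(y)\,dx\,dy$ on $\{d(x,y)<R\}/\Gamma_i$ is finite and symmetric in $x$ and $y$. So the set $\{q(y)<q(x)\}$ has at most half of its mass, that is,
$$\int f_i^R\,dP_i\leq\frac12\int t_i^R\,dP_i.$$
By Proposition \ref{cover} and volume convergence, $t_i^R\to1$ uniformly on $A_i$. Hence $\limsup_i\int f_i^RdP_i\leq\frac12$.

The vectors $(f_i^R(x))_{R\geq1}$ lie in a compact product of intervals. Let $\lambda$ be a weak limit of their laws under $P_i$. Each point $(f^R)_R$ in the support of $\lambda$ is a subsequential limit of such vectors at points $x_i\in A_i$. Along a further subsequence the groups converge, and the limit is not discrete by assumption. With $\Omega$ as in Lemma \ref{drop}, Proposition \ref{cover} and volume convergence give
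$$f^R\geq\vol(\Omega\cap B_R(o))/V(R).$$
So $\liminf_Rf^R\geq1$ on the support of $\lambda$. By Fatou's lemma $\liminf_R\int f^Rd\lambda\geq1$. But each of these integrals is at most $\frac12$.
\end{proof}

The next lemma is a version of \cite[Theorem 2.1]{CRX}. We include a short topological proof.

\begin{Lem}\label{free}
Let $(\tilde M_i,\tilde x_i,\Gamma_i)\to(\HH^n,o,G)$ with $G$ discrete, and let $z_i\to z$. There is $r>0$ such that, for large $i$, no nontrivial element of $\Gamma_i$ moves $z_i$ by at most $r$.
\end{Lem}

\begin{proof}
Choose $r$ so that every $g\in G$ with $d(z,gz)\leq2r$ fixes $z$. Let $F_i$ be the finite set of elements moving $z_i$ by at most $r$. Then $\op{diam}(F_iz_i)\to0$, so $F_i$ is a subgroup for large $i$. Suppose it contains a subgroup $F$ of prime order $p$.

The sets $U_j=N_{jr}(Fz_i)$, $1\leq j\leq n+3$, are $F$-invariant. By (2.2.3), for large $i$ each inclusion $U_j\subset U_{j+1}$ factors through an embedded ball, so it is null-homotopic. By induction on skeleta we get an $F$-equivariant map from the $(n+2)$-skeleton of $EF$ to $\tilde M_i$. Hence the inclusion of the $(n+2)$-skeleton of $BF$ into $BF$ factors, up to homotopy, through the $n$-manifold $\tilde M_i/F$. This is impossible, because the inclusion is injective on $H^{n+1}(BF;\ZZ/p)\neq0$.
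\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Take $x_i$ from Proposition \ref{discrete}. By Lemma \ref{free}, $G$ acts freely. The quotients $M_i$ converge to $\HH^n/G$ by \cite{FY}. They do not collapse, because the covering maps are injective on balls of locally uniform radius.
\end{proof}

\section{Construction of metrics of almost maximal volume entropy}

In this section we prove Theorem \ref{T2}. Fix $N_*$ as in Theorem \ref{fib}, fix a smooth triangulation of it, and lift the triangulation to all covers. The letter $C$ denotes constants depending only on these choices.

The \emph{dual graph} joins the barycenters of adjacent $n$-simplices through their common face. Fix $r_0\in(0,1)$, smaller than the injectivity radius of $N_*$, such that the dual graph stays at distance at least $5r_0$ from the $(n-2)$-skeleton. A geodesic segment of length $t$ is followed, within distance $C$, by an edge path with at most $C(t+1)$ edges. The same holds for the dual graph.

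\subsection{Removing a sparse set}

\begin{Lem}\label{sparse}
Given $L,\theta>0$, there are a finite cover $Y$ of $N_*$ with injectivity radius greater than $L$, and a subcomplex $H_0\subset Y$, such that

{\rm(4.1.1)} $\vol N_{L+1}(H_0)\leq\theta\vol(Y)$;

{\rm(4.1.2)} the complement of any open neighborhood of $H_0$ embeds in a closed simply connected $n$-manifold $W$, and $W=S^3$ if $n=3$.
\end{Lem}

\begin{proof}
By residual finiteness, $N_*$ has a finite cover $N$ with injectivity radius greater than any given $L_1\geq L$. The group $\pi_1(N)$ again maps onto $\ZZ$ with finitely generated kernel. Let $N_\infty$ be the infinite cyclic cover, let $\tau$ generate its deck group, and put $Y=N_\infty/\langle\tau^k\rangle$ with $k$ large.

If $n=3$, then $Y$ fibers over the circle with closed orientable fiber $\Sigma$. Let $H_0$ be the union of the closed simplices meeting one fiber. The volume of $N_{L+1}(H_0)$ is bounded independently of $k$, and $Y\setminus H_0\subset\Sigma\times(0,1)\subset S^3$.

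Let $n\geq4$. Choose a finite connected graph in the $1$-skeleton of $N_\infty$ that carries generators of $\pi_1(N_\infty)$, and a vertex $x$ of it. Add an edge path that follows a minimizing geodesic $c$ from $x$ to $\tau^kx$. Let $H_0$ be the image of this graph in $Y$. It carries generators of $\pi_1(Y)$. Surgery on generating loops in a small neighborhood of $H_0$ produces $W$, since $Y$ is orientable and $n\geq4$.

It remains to bound the length of $c$. Take a proper function $\psi$ on $N_\infty$ with $\psi\circ\tau=\psi+1$ and $\psi(x)=0$. A component of $c\setminus\psi^{-1}[0,k]$ has both ends on $\psi^{-1}(0)$ or both on $\psi^{-1}(k)$. So its length is at most $\op{diam}\psi^{-1}(0)$. Thus $N_{L_1}(c)$ has volume at most $(k+O(1))\vol(N)$ as $k\to\infty$. Balls of radius $L_1$ centered at points spaced $2L_1$ apart on $c$ are embedded and disjoint. Hence
$$\limsup_{k\to\infty}\frac{\op{length}(c)}{\vol(Y)}\leq\frac{2L_1}{V(L_1)}.$$
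Taking first $L_1$ and then $k$ large gives (4.1.1).
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
We choose small numbers $\eta>0$ and $\kappa>0$, and then a large number $L$, in this order. Put $\ell=\kappa L$. Let $R$ be a large constant, depending only on $\eta$, to be fixed in Step 5. Take $Y$ and $H_0$ from Lemma \ref{sparse} with $\theta=1/(4L+8)$, and put $Y_1=\{d(\cdot,H_0)\geq L\}$.

\smallskip
Step 1: Markers.

Let $\mathcal P$ be a maximal $\ell$-separated subset of $Y_1$. Then $\#\mathcal P\leq\vol(Y)/V(\ell/2)$. For $p\in\mathcal P$, choose an $n$-simplex containing $p$, with barycenter $o_p$, and an $(n-1)$-face $F_p$ of it. We call $F_p$ a \emph{marker}.

Consider the graph on $\mathcal P$ that joins points at distance at most $3\ell$, and choose a spanning tree in each of its components. For each tree edge $pq$, join $F_p$ to $F_q$ by an edge path following the segment $pq$. Let $Z$ be the union of these paths and of all the $\partial F_p$. It lies in the $(n-2)$-skeleton, at distance greater than $L/2$ from $H_0$, and it has at most $C\ell\,\#\mathcal P$ simplices.

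Put $H=H_0\cup Z$ and $O=N_R(H)\cup(Y\setminus Y_1)$. For large $L$,
\begin{equation}\label{obst}
(L+2)\frac{\vol N_1(O)}{\vol(Y)}\leq(L+2)\left(\frac{C\ell\,V(R+C)}{V(\ell/2)}+\theta\right)\leq\frac12.
\end{equation}

\smallskip
Step 2: A graph of large degree.

The pairs $(x,y)\in Y\times Y$ with $d(x,y)<L$ have measure $\vol(Y)V(L)$. Call such a pair \emph{good} if the segment $xy$ misses $O$. If it meets $O$, then the unit speed geodesic from $x$ towards $y$ lies in $N_1(O)$ at one of the times $0,1,\dots,\lceil L\rceil$. By \eqref{obst} and the invariance of the Liouville measure, the good pairs have at least half of the total measure.

Call $p,q\in\mathcal P$ \emph{neighbors} if there is a good pair $(x,y)$ with $d(x,p)\leq\ell$ and $d(y,q)\leq\ell$. We allow $p=q$. Each ordered pair of neighbors accounts for measure at most $V(\ell)^2$, and $\#\mathcal P\leq\vol(Y)$. So there are at least $2d\,\#\mathcal P$ ordered pairs of neighbors, where
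$$d=\left\lfloor\frac{V(L)}{4V(\ell)^2}\right\rfloor,\qquad\ln d=(n-1)(1-2\kappa)L+o(L).$$
Delete, one at a time, points with fewer than $d$ remaining neighbors. Each deletion removes fewer than $2d$ ordered pairs, so some points remain. Let $\mathcal P_0$ be a connected component of what remains. Each of its points has at least $d$ neighbors in $\mathcal P_0$, and at most $e^{2nL}$ by packing.

A good segment lies in $Y_1$, so it is shadowed by a chain of points of $\mathcal P$ with steps at most $3\ell$. Hence $\mathcal P_0$ lies in a single tree of Step 1.

\smallskip
Step 3: Labels.

Fix a finite symmetric generating set of $\pi_1(M)$, and let $\mathcal B(j)$ be the word ball of radius $j$. Put $\omega=\lim j^{-1}\ln\#\mathcal B(j)>0$. Let $s$ be maximal with $\#\mathcal B(s)\leq d/L^2$. Then
\begin{equation}\label{omega}
\omega s=(n-1)(1-2\kappa)L+o(L).
\end{equation}
We claim that there are labels $\gamma_p\in\mathcal B(s)$, $p\in\mathcal P_0$, such that every element of $\mathcal B(s)$ is the label of some neighbor of each $p\in\mathcal P_0$.

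As in \cite{FHKS}, choose the labels independently and uniformly. The probability of failure at a given $p$ is at most $de^{-L^2}$. This event is independent of the family of all but at most $e^{4nL}$ of the other failure events. For large $L$ we have $de^{1-L^2}(e^{4nL}+1)\leq1$, so the Lov\'asz local lemma \cite{AS} proves the claim. Put $\gamma_p=1$ for $p\notin\mathcal P_0$.

\smallskip
Step 4: The embedding.

Remove from $Y$ an open regular neighborhood of $H$ contained in $N_{r_0}(H)$, and call the remaining compact manifold $A$. By (4.1.2), $Y$ minus the component around $H_0$ of this neighborhood lies in $W$. Each $F_p\cap A$ is a properly embedded $(n-1)$-disc. Thin product neighborhoods of these discs are disjoint $1$-handles in $A$. Let $A'$ be $A$ with these handles removed.

By Step 2, the handles of all $p\in\mathcal P_0$ lie in one component $Q$ of the closure of $Y\setminus A'$. This component is far from $H_0$, so $Q\subset W$. Form $M\#W$ at an interior point of $Q$ outside the handles.

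For each $p\in\mathcal P_0$, replace the core of its handle by an arc in $Q\#M$ with the same germs at its ends, which enters $M$ and there runs along a loop representing $\gamma_p$. Since $n\geq3$, the arcs can be taken embedded, disjoint from each other, and disjoint from the other handles. Since $M\#W$ is orientable, they can be thickened to handles that agree with the old ones near their ends.

This gives a smooth embedding $A\subset M\#W$. Compose it with the map $M\#W\to M$ that collapses $W$. A path in $A$ with ends in $A'$ then becomes a based loop in $M$. Its class, which we call the \emph{word} of the path, is the ordered product of the $\gamma_p^{\pm1}$ over its crossings of the markers.

\smallskip
Step 5: The metric.

Let $R_1\geq1$ be large. Mollify the function $\min\{1,(d(\cdot,H)-3r_0)_+/R_1\}$ on $Y$ with a fixed radial kernel supported in the $r_0$-ball. The result $f$ satisfies
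$$0\leq f\leq1,\qquad|\nabla f|+|\nabla^2f|\leq C/R_1\leq\eta.$$
Moreover $f=0$ on $N_{2r_0}(H)$, $f\geq r_0/R_1$ outside $N_{5r_0}(H)$, and $f=1$ outside $N_{R_1+4}(H)$. Fix $R_1$ depending only on $\eta$. Take $R$ to be $R_1+10$ plus twice the largest diameter of a simplex.

Extend $f$ by zero from $A$ to $M\#W$. Let $g_1$ be any metric on $M\#W$ that equals the hyperbolic metric near the support of $f$. For $\sigma\in(0,1)$ put
$$w=\sigma+(1-\sigma)f,\qquad g=w^{-2}g_1.$$
On a plane with $g_1$-orthonormal basis $e_1,e_2$,
$$\sec_g=w^2\sec_{g_1}+w\left(\nabla^2w(e_1,e_1)+\nabla^2w(e_2,e_2)\right)-|\nabla w|^2.$$
Near the support of $f$ this lies in $[-1-3\eta,2\eta]$. Elsewhere it equals $\sigma^2\sec_{g_1}$. So for small $\sigma$,
\begin{equation}\label{curv}
-1-3\eta\leq\sec_g\leq2\eta.
\end{equation}

\smallskip
Step 6: The entropy.

We claim that neighbors $p,q\in\mathcal P_0$ are joined by a path from $o_p$ to $o_q$ with word $\gamma_q$ and $g$-length at most $L+C_1\ell$. Here $C_1$ depends on $\eta$, but not on $\kappa$, $L$ or $\sigma$.

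Let $(x,y)$ be a good pair for $p,q$. The segment $xy$ has $g$-length less than $L$ and meets no marker. Join $x$ and $y$ to the barycenters of simplices containing them; by the choice of $R$ these short paths meet no marker, and $f=1$ on them. Continue to $o_p$ and $o_q$ by dual paths with at most $C\ell$ edges.

If a dual edge crosses a marker, replace it by the rest of the dual cycle around an $(n-2)$-face of that marker. This detour has at most $C$ edges and crosses no marker. Finally, append at $o_q$ one full dual cycle around an $(n-2)$-face of $F_q$, oriented so that its word is $\gamma_q$. All these dual edges stay at distance at least $5r_0$ from $H$, where $w\geq r_0/R_1$. The claim follows.

Fix $p_0\in\mathcal P_0$. Each element of $\mathcal B(js)$ is a product of $j$ elements of $\mathcal B(s)$. By Step 3, it is the word of a path from $o_{p_0}$ to some $o_p$, of length at most $j(L+C_1\ell)$. We close this path by a path with trivial word, chosen once for each $p\in\mathcal P_0$. Letting $j\to\infty$ and using \eqref{omega}, we get
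$$h(M\#W,g)\geq\frac{\omega s}{L+C_1\ell}=(n-1)\frac{1-2\kappa}{1+C_1\kappa}+o(1)\qquad(L\to\infty).$$
By \eqref{curv}, the metric $(1+3\eta)g$ has the required properties when $\eta$ is small, $\kappa$ is small in terms of $\eta$, and $L$ is large. \qed

\section{Proof of Theorem \ref{T1}}

Statement (1.1.1) follows from Theorem \ref{T2}, since $h=0$ when $\pi_1(M)$ has subexponential growth. It remains to prove (1.1.2). For the $3$-manifold topology used here see \cite{AFW}.

\subsection{Bounded volume forces a hyperbolic piece}

\begin{Prop}\label{piece}
Let $M_i$ be closed orientable $3$-manifolds with $\Ric\geq-2$, $\vol(M_i)\leq v$ and $h(M_i)\to2$. After passing to a subsequence, there is a hyperbolic $3$-manifold $N$ of finite volume such that one of the following holds.

{\rm(5.1.1)} $N$ is closed, and each $M_i$ is diffeomorphic to $N$.

{\rm(5.1.2)} $N$ is not closed, and each $M_i$ has a hyperbolic piece obtained from $N$ by Dehn filling a possibly empty set of cusps, along slopes whose lengths tend to infinity.
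\end{Prop}

\begin{proof}
Let $N=\HH^3/G$ be given by Theorem \ref{T3}. Volume convergence gives $\vol(N)\leq v$. If $N$ is closed, apply (2.2.3).

Otherwise let $N_0$ be obtained from $N$ by removing cusp neighborhoods. By (2.2.3), $N_0$ embeds in $M_i$ for large $i$. In dimension three the embeddings may be approximated by smooth ones. So $N_0$ is orientable and its boundary consists of tori.

By Lemma \ref{free}, the covering maps of the $M_i$ are injective on balls of locally uniform radius. Hence, for a fixed loop in $N_0$, the lifts to $\tilde M_i$ of its images converge to its lift to $\HH^3$. So a fixed essential loop in $N_0$ is essential in $M_i$ for all large $i$.

Let $B_i$ be the closure of $M_i\setminus N_0$. For each boundary torus that compresses in $B_i$, choose a compressing disc. By an innermost disc argument the discs can be taken disjoint. Their boundary slopes are trivial in $\pi_1(M_i)$, so the lengths of these slopes tend to infinity. Attach the corresponding $2$-handles to $N_0$, and cap off the resulting spheres. This gives a Dehn filling $N_i$ of $N_0$, which is hyperbolic for large $i$ by Thurston's Dehn surgery theorem \cite{Th}.

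Cut $M_i$ along these spheres and cap off. If $N_i$ is closed, it is a prime summand of $M_i$. If not, its boundary tori are incompressible on both sides. Decompose the complement of $N_i$ along further spheres. Then $N_i$ lies in an irreducible summand of $M_i$, with incompressible boundary. Being hyperbolic, it is a piece of the torus decomposition.
\end{proof}

Now let all $M_i$ be diffeomorphic to $M$. In case (5.1.2), suppose that some cusp is filled for infinitely many $i$. The cores of the filling tori are closed geodesics whose lengths tend to zero \cite{Th}. But $M$ has only finitely many hyperbolic pieces, and each has a unique hyperbolic metric of finite volume, with positive systole. So no cusp is filled for large $i$, and $N$ is a cusped hyperbolic piece of $M$. This proves the necessity in (1.1.2).

\subsection{Metrics of bounded volume}
The converse is a cusp modification of the kind used in \cite{SS}. If $M$ is hyperbolic there is nothing to prove. Otherwise write $M=N_0\cup B$, where $N_0$ is a $\pi_1$-injective compact core of a cusped hyperbolic piece $N$. Each cusp of $N$ has the metric $dt^2+e^{-2t}g_T$, $t\geq0$, with $g_T$ a flat torus. The curvatures of a metric $dt^2+\phi^2g_T$ lie between $-\phi''/\phi$ and $-(\phi'/\phi)^2$.

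First we fix a metric on $B$ with $\sec\geq-1$ which near each boundary torus equals $dt^2+e^{2t}g_T$, with $t\geq0$ increasing into $B$. Take any metric that is a product with cross-section $g_T$ near the boundary. Scale it by a constant $\lambda^2>1$ so that $|\sec|\leq1$. Add collars $dt^2+\phi^2g_T$ on which $\phi$ grows from $1$ to $\lambda$, while $(\ln\phi)'$ decreases from the constant $1$ to the constant $0$. On the collars $\phi''/\phi\leq1$ and $|\phi'/\phi|\leq1$, as required.

Let $\beta:[0,\infty)\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ on $[1,\infty)$. Join $N_0$ to $B$ along each torus by a neck $0\leq t\leq2\tau$, with
$$\phi(t)=\beta(2\tau-t)\,e^{-t}+\beta(t)\,e^{t-2\tau}.$$
On $[1,2\tau-1]$ we have $\phi=2e^{-\tau}\cosh(t-\tau)$. So the resulting metrics $g_\tau$ on $M$ satisfy $\sec\geq-1-O(e^{-2\tau})$. Their volumes are bounded, and they converge to the hyperbolic metric on compact subsets of $N$.

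The lattice $\pi_1(N)$ has growth rate $2$. Given $\eta>0$, Theorem \ref{yang} provides a subsemigroup of growth rate greater than $2-\eta$, whose geodesic loops at a fixed base point stay in a compact subset of $N$. Distinct loops remain distinct in $\pi_1(M)$, and their lengths change by a factor that tends to $1$ uniformly. Hence $\liminf_{\tau\to\infty}h(M,g_\tau)\geq2-\eta$ for every $\eta$. Rescaling $g_\tau$ by factors tending to $1$ gives $\sec\geq-1$ and completes the proof. \qed

\end{document}
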